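# Suppression of drift waves by weak shear, and the subcritical threshold of the Hasegawa–Wakatani system

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the modified Hasegawa–Wakatani equations on $\mathbb T\times\mathbb R$, without viscosity or diffusivity, near a uniform shear flow of rate $S$. For $S=0$ every non-zonal wavenumber is exponentially unstable. We prove that for every $S>0$ the equilibrium is nonlinearly asymptotically stable in the Gevrey classes $1/s$, $s>1/2$. The solution converges to a zonal state, and the radial velocity and the density fluctuation decay like $t^{-2}$. As $S\to0$ the maximal linear amplification is $G\approx e^{\mathcal A/S}$, with $\mathcal A$ explicit, and stability holds for data of size $G^{-2}$ times a power of $S$. Conversely, certain exponentially small analytic data grow to order one. The transition threshold is therefore exponentially small in $1/S$, and we give explicit upper and lower bounds for its exponent.

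**Contents.** 1. Introduction. 2. Outline of the proof. 3. Continuation and early times. 4. Multiplier and paraproduct tools. 5. High norm estimate. 6. Coordinate system control. 7. Above the threshold. A. Gevrey inequalities. B. Elliptic estimates.

## 1 Introduction

The modified Hasegawa–Wakatani equations [10, 19] are a standard model of resistive drift waves at the edge of a magnetized plasma. Let $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$ be the poloidal variable and $y\in\mathbb R$ the radial one. A disturbance of the $E\times B$ flow $(Sy,0)$ solves

$$
\begin{aligned}
\partial_t\omega+Sy\partial_x\omega+u\cdot\nabla\omega&=\alpha(\phi-n)_{\neq},\\
\partial_tn+Sy\partial_xn+u\cdot\nabla n&=\alpha(\phi-n)_{\neq}-\kappa\partial_x\phi,\\
u=\nabla^\perp\phi=(-\partial_y\phi,\partial_x\phi),&\qquad\Delta\phi=\omega .
\end{aligned}\tag{1.1}
$$

Here $\phi$ is the electrostatic potential, $n$ the density fluctuation, $\alpha>0$ the adiabaticity parameter and $\kappa\ne0$ the background density gradient. We write $g_0$ for the average of $g$ in $x$, and $g_{\neq}=g-g_0$. We ask whether shear can stabilize the unstable equilibrium of (1.1) for all time without help from viscosity, and how large a disturbance it then tolerates.

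### 1.1 History and context

Suppression of drift-wave turbulence by sheared flow is the accepted explanation of transport barriers in fusion plasmas; see Biglari, Diamond and Terry [5] and the review [22]. At the linear level the mechanism is understood. Shear moves each wave out of the range where it grows appreciably, so the growth is transient; see [18] for the Hasegawa–Wakatani system. Any remaining turbulence is subcritical, meaning that it needs a disturbance of finite size. Schekochihin, Highcock and Cowley [21] proposed the maximal linear amplification as the quantity governing its onset, and Pringle, McMillan and Teaca [20] computed threshold amplitudes in a related model.

Linear theory does not decide the matter. As stressed by Trefethen et al. [23], the nonlinearity can return amplified disturbances to the growing modes. Without viscosity the amplified waves are never removed, and they can seed new ones at arbitrarily late times.

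For the 2D Euler equations, Bedrossian and Masmoudi [4] controlled these *echoes* and proved nonlinear inviscid damping near Couette flow in Gevrey classes. Their theorem has been extended to monotone shears [12, 17], to vorticity reaching a wall [11], and to partially dissipative Boussinesq and MHD systems [16, 24]. In these works the medium has no instability for the shear to remove. Results in which shear does overcome an instability, such as [7] for the Kuramoto–Sivashinsky equation, rely on strong shear together with diffusion. For the Hasegawa–Wakatani equations there is a well-posedness theory with dissipation [13]. We know of no nonlinear stability theorem in the inviscid, drift-unstable regime.

### 1.2 Linearized equations

Let $q=\omega-n$ be the potential vorticity and $f=(f^1,f^2)=(q,n)$. Then (1.1) becomes

$$
\partial_tf+Sy\partial_xf+u\cdot\nabla f+\mathsf Df=\mathsf L\phi_{\neq},\qquad\Delta\phi=f^1+f^2,\tag{1.2}
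$$

where $\mathsf Df=(0,\alpha n_{\neq})$ and $\mathsf L=(\kappa\partial_x,\ \alpha-\kappa\partial_x)$. In the variables $(x-Sty,y)$ the linearization is

$$
\partial_t\hat f(k,\xi)=\mathsf M(k,\xi-Skt)\hat f(k,\xi).\tag{1.3}
$$

Here $\mathsf M(0,\zeta)=0$, and for $k\neq0$ and $\rho^2=k^2+\zeta^2$,

$$
\mathsf M(k,\zeta)f=-(0,\alpha f^2)-\rho^{-2}(f^1+f^2)\,(i\kappa k,\ \alpha-i\kappa k).
$$

In particular,

$$
\mathsf M+\mathsf M^*\le4(\alpha+|\kappa|)\,|k|\rho^{-2}.\tag{1.4}
$$

#### 1.2.1 No shear: the drift-wave instability

The eigenvalues of $\mathsf M$ are

$$
\sigma_\pm=\tfrac12\Big(-\alpha(1+\rho^{-2})\pm\sqrt{\alpha^2(1+\rho^{-2})^2-4i\alpha\kappa k\rho^{-2}}\Big).
$$

Hence $\Lambda(k,\zeta):=\operatorname{Re}\sigma_+>0$ for all $k\ne0$, and $\operatorname{Re}(\sigma_+-\sigma_-)\ge\alpha$. Set

$$
\Lambda_*=\max\Lambda,\qquad
\mathcal A=\max_{k\ge1}\frac1k\int_{\mathbb R}\Lambda(k,\zeta)\,d\zeta,\qquad
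\mathcal A_0=\sup_{k\ge1,\ I}\frac1k\int_I\Lambda(k,\zeta)\,d\zeta,
$$

where $I$ ranges over the compact intervals on which $\Lambda(k,\cdot)>\Lambda_*/2$. By (1.4) the maxima exist, and $0<\mathcal A_0\le\mathcal A<\infty$.

#### 1.2.2 Positive shear: transient amplification

Let $\mathsf U(t,\tau)$ be the propagator of (1.3), and define

$$
G=\sup_{k,\ \xi,\ t\ge\tau}|\mathsf U(t,\tau)|,\qquad\beta=1+\frac{\alpha+|\kappa|}{S}.
$$

Thus $G$ is the largest factor by which the linear flow amplifies $\|f\|_{L^2}$.

**Proposition 1.1.** *For all $S>0$ we have $1\le G\le e^{2\pi\beta}$. For fixed $\alpha,\kappa$ and small $S$, solutions of (1.3) with $k\neq0$ satisfy*

$$
|\hat f(t)|\lesssim|\hat f(\tau)|\exp\int_\tau^t\Lambda(k,\xi-Skt')\,dt',\qquad0\le\tau\le t.\tag{1.5}
$$

*If $\hat f(0)$ is an eigenvector for $\sigma_+$, the reverse inequality also holds, and $\hat f(t)$ stays within an angle $O(S)$ of the eigenspace of $\sigma_+$. In particular $G\approx e^{\mathcal A/S}$.*

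*Proof.* The first claim follows from (1.4) and $\int|k|\rho^{-2}dt\le\pi/S$.

Let $P_\pm$ be the spectral projections of $\mathsf M$. Because of the spectral gap they are bounded, and $|\partial_tP_\pm|\lesssim Sk^2\rho^{-3}$. The last quantity is at most $S$, and its time integral is at most $2$. The components $f_\pm=P_\pm\hat f$ solve
$$\partial_tf_\pm=\sigma_\pm f_\pm+(\partial_tP_\pm)\hat f,$$
which gives (1.5). The ratio $\theta=|f_-|/|f_+|$ satisfies $\theta'\le-\alpha\theta+CS(1+\theta)^2$. If $\theta(0)=0$ it therefore remains $O(S)$, and the equation for $f_+$ gives the lower bound. ∎

### 1.3 Zonal states

Every pair $u=(u^1(y),0)$, $n=n(y)$ is a steady solution of (1.1), so one can expect convergence only to some member of this family. We work with $u\in L^2$. Averaging (1.1) gives

$$
\partial_tu^1_0=(u^2\omega)_0=-\partial_y(u^1u^2)_0,\qquad\partial_tn_0=-\partial_y(nu^2)_0 .\tag{1.6}
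$$

The quantity $(nu^2)_0$ is the radial particle flux.

### 1.4 Statement of results

Fix $s\in(1/2,1)$. With $p=(k,\xi)$, define the Gevrey norms

$$
\|g\|_{\lambda,N}^2=\sum_k\int\langle p\rangle^{2N}e^{2\lambda|p|^s}|\hat g(p)|^2d\xi,\qquad\|g\|_\lambda=\|g\|_{\lambda,0}.
$$

**Theorem 1.** *Let $\lambda_0>\lambda'>0$. There are $c_0,C_0>0$, depending only on $s,\lambda_0,\lambda'$, such that the following holds for all $\alpha,\kappa$ and all $S>0$. If $u_{in}$ is divergence free and*

$$
\varepsilon:=\|u_{in}\|_{\lambda_0}+\|n_{in}\|_{\lambda_0}\le c_0\,S\beta^{-7}G^{-2},\tag{1.7}
$$

*then the solution of (1.1) is global. With $E=C_0\beta^6G\varepsilon$, and with norms in $L^2\cap L^\infty$ unless indicated, it satisfies:*

*(i) damping of the fluctuations,*

$$
\|u^1_{\neq}\|\le\frac{E}{\langle St\rangle},\qquad
\|u^2\|+\|\phi_{\neq}\|\le\frac E{\langle St\rangle^2},\qquad
\|n_{\neq}\|\le E\Big(e^{-\alpha t/2}+\frac{S}{\alpha\langle St\rangle^2}\Big);
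$$

*(ii) convergence to a zonal state $(u_\infty(y),n_\infty(y))$,*

$$
\|u^1_0-u_\infty\|\le E\langle St\rangle^{-2},\qquad\|n_0-n_\infty\|\le E\langle St\rangle^{-1};
$$

*(iii) scattering of the potential vorticity: for large $t$, the map $y\mapsto v=y+S^{-1}u^1_0(t,y)$ is a diffeomorphism and $q(t,x,y)=Q(t,x-Stv,v)$, where $\|Q(t)\|_{\lambda'}\le E$ and $Q(t)$ converges in this norm as $t\to\infty$.*

The exponential smallness in (1.7) cannot be avoided.

**Theorem 2.** *Fix $\alpha,\kappa,\lambda_0$ and $0<b<\mathcal A_0$. There are $c_1,C_1>0$ such that for all small $S$ there is a datum with compact Fourier support and $\|u_{in}\|_{\lambda_0}+\|n_{in}\|_{\lambda_0}\le e^{-b/S}$ whose solution satisfies $\|u^2(t)\|_{L^2}\ge c_1$ at some time $t\le C_1/S$.*

Define the *transition threshold* $\varepsilon_*(S)$ as the supremum of those $\varepsilon$ for which every datum of size at most $\varepsilon$ gives a global solution with $\sup_t\|u^2\|_{L^2}\le S$ and $\|u^2\|_{L^2}\to0$. Proposition 1.1 and the two theorems give

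$$
0<\mathcal A_0\le\liminf_{S\to0}S\log\frac1{\varepsilon_*(S)}\le\limsup_{S\to0}S\log\frac1{\varepsilon_*(S)}\le2\mathcal A.\tag{1.8}
$$

**Remark 1.1.** There is no critical shear rate: Theorem 1 applies however small $S$ is compared with the growth rate $\Lambda_*$. For $S\ge\alpha+|\kappa|$ it allows data of size $cS$.

**Remark 1.2.** By (i), the particle flux is $O(t^{-4})$. Hence the total transport across every radius is finite.

**Remark 1.3.** We do not determine whether $S\log\varepsilon_*(S)$ converges, or whether $s>1/2$ is optimal for (1.1). For the Euler equations, Gevrey stability fails when $s<1/2$ [8], and undamped solutions exist at low regularity [15].

### 1.5 Discussion of Theorems 1 and 2

Three effects have to be controlled together.

The linear coupling is large and destabilizing. We absorb it with a bounded, time-dependent multiplier, following the ghost weight of Alinhac [1] and its use for shear flows by Zillinger [25] and by Bedrossian, Germain and Masmoudi [3]. Our multiplier is a matrix built from the exact propagator, which is why (1.7) involves the true gain $G$.

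The echoes cause a loss of regularity at the Orr critical times. We control it with a version of the weight of [4].

The zonal flow changes the mixing. We use the mean velocity as a coordinate, as in [4], but freeze it on each interval $[T,2T]$ and update it at the end. Freezing a slowly varying shear is familiar from viscous problems [6]. Here it allows us to spend a radius $(\log T)^{-2}$ on each interval. These losses are summable, and they make the coefficients smoother than the unknown, so no system of equations for the coordinates is needed.

Theorem 2 uses the bootstrap method of Guo and Strauss [9]; see also [2].

### 1.6 Notations and conventions

From now on $\|\cdot\|$ is the $L^2$ norm. Functions of $p$ act as Fourier multipliers. In a product, $p$ is the output frequency, $p'=(k',\xi')$ is the frequency of one factor, and $r=p-p'$. Except in §1.2 and §7, implicit constants depend only on $s,\lambda_0,\lambda'$.

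We may increase $\lambda'$, so we assume $\lambda'>s\lambda_0$. Set $\lambda_j=\lambda'+j(\lambda_0-\lambda')/5$ for $j=1,\dots,4$.

## 2 Outline of the proof

### 2.1 Normalization and continuation of solutions

Replacing $f(t)$ by $S^{-1}f(t/S)$ divides $\alpha,\kappa,\varepsilon$ by $S$ and leaves $\beta$ and $G$ unchanged. Until §7 we therefore take $S=1$. Put

$$
K=4\beta^{1/2}G,\qquad T_0=T_*\beta^2 .
$$

We choose first $T_*$ large, then a constant $c_*$ small, and finally $c_0$ small. All three depend only on $s,\lambda_0,\lambda'$.

**Lemma 2.1** (Continuation). *Data $(u,n)\in H^\infty$ give a unique maximal solution, which depends continuously on the data. It persists as long as $\|f\|_{H^4}+\|u^1_0\|_{H^4}$ stays bounded. For every $s'\in(0,1)$, Gevrey regularity of index $s'$ is propagated, with a positive radius on compact time intervals.*

We prove all estimates for data with compact Fourier support. The general case follows by approximation and Fatou's lemma. For such data the solution is Gevrey of some index $s'>s$, a property preserved by composition and inversion of Gevrey diffeomorphisms (see the appendix of [4]). Consequently all the energies below are finite and locally Lipschitz in time.

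### 2.2 The coordinate transformation

A *frame* is a function $a(v)$, independent of time, with $|a'|\le1/2$. It defines coordinates $(z,v)$ by

$$
y=v+a(v),\qquad z=x-tv .
$$

Write $B=(1+a')^{-1}$, $\partial_L=\partial_v-t\partial_z$ and $\Delta_L=\partial_z^2+\partial_L^2$, so that $\partial_y=B\partial_L$. We keep the names $f$ and $\omega=f^1+f^2$ in the new variables. We write $\varphi$ for $\phi_{\neq}$ and set

$$
w(t,v)=y+u^1_0(t,y)-v .
$$

With $\nabla=\nabla_{z,v}$, equations (1.2) and (1.6) become

$$
\begin{aligned}
&\partial_tf+U\cdot\nabla f+\mathsf Df=\mathsf L\varphi,\qquad U=(w,0)+B\nabla^\perp\varphi,\\
&\partial_z^2\varphi+(B\partial_L)^2\varphi=\omega_{\neq},\\
&\partial_tw=(\omega\,\partial_z\varphi)_0=B\partial_v(B\,\partial_L\varphi\,\partial_z\varphi)_0 .
\end{aligned}\tag{2.1}
$$

Also $u^1_{\neq}=-B\partial_L\varphi$ and $u^2=\partial_z\varphi$.

The *flat frame* is $a=0$. The *natural frame at time $t$*, denoted $\bar a(t)$, is the frame for which $w(t)=0$. We write $\bar f(t)$ for $f(t)$ expressed in this frame.

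For $k\neq0$ let

$$
\rho(t,k,\xi)=\big(k^2+(\xi-kt)^2\big)^{1/2},\qquad\gamma=|k|\rho^{-2},
$$

and set $\gamma=0$ for $k=0$. For $k\ne0$,

$$
\rho\gtrsim\frac{\langle t\rangle}{\langle p\rangle},\qquad\rho\ge\frac{|p|}{2+t},\qquad\int_{\mathbb R}\gamma\,dt\le\pi .\tag{2.2}
$$

A bound on $f$ implies damping, as shown in Appendix B.

**Lemma 2.2** (Damping). *Let $\lambda'\le\lambda-\eta<\lambda\le\lambda_0$, $\|a\|_{\lambda,15}\le c_*$ and $\|f(t)\|_\lambda\le X$. Then*

$$
\big\|\big(\langle t\rangle^2\nabla\varphi,\ \langle t\rangle^2B\nabla\varphi,\ \langle t\rangle B\partial_L\varphi,\ \langle t\rangle^3\partial_tw\big)\big\|_{\lambda-\eta,16}\lesssim\eta^{-C}X(1+X).
$$

The next lemma, proved in §6, passes from a given frame to the natural one.

**Lemma 2.3** (Change of frame). *Let $t\ge T_*$ and $\lambda_1\le\lambda\le\lambda_0$. Suppose that in a frame $a$ with $|a'|\le1/4$,*

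$$
\|(t^2w(t),f(t),a)\|_{\lambda,16}\le X\le t^{1/8}.
$$

*Then the natural frame at time $t$ exists, and*

$$
\|(\bar f(t)-f(t),\ \bar a(t)-a)\|_{\lambda-t^{-1/2},15}\lesssim Xt^{-7/8}.
$$

### 2.3 The toy model and design of the norm

Fix $T\ge T_0$ and $t\in[T,2T]$. The *resonant* frequencies are

$$
\mathcal R(t)=\{p:\ k\ne0,\ \rho\le T/10\}.
$$

For motivation only, couple a resonant mode to a non-resonant neighbour through a low-frequency wave of size $\epsilon$:

$$
\partial_tf_{NR}=\epsilon\frac{|k|T}{\rho^2}f_R,\qquad\partial_tf_R=\epsilon\frac{|k|}{T}f_{NR}+\mathsf Mf_R .
$$

Without the last term this is the toy model of [4]. If $f_R$ is given the extra weight $T/\rho$, both couplings become $\epsilon|k|/\rho$. The norm should therefore weaken at the rate $|k|/\rho$. The term $\mathsf M$ is handled by a separate symmetrizer.

Accordingly, let $J=T/(10\rho)$ on $\mathcal R$ and $J=1$ elsewhere. Define

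$$
\mu(t,\xi)=\sum_{l\ne0}\frac{|l|}{\rho(t,l,\xi)}\mathbf 1_{(l,\xi)\in\mathcal R(t)},\qquad\Gamma(t,\xi)=\int_T^t\mu(\tau,\xi)\,d\tau .
$$

At most one term of the sum is nonzero, so $\mu\le1$ and $\Gamma\le T$. Let $\chi(p)=\min\{1,(2-|p|/T^2)_+\}$ and $\ell=(\log T)^{-2}$. Given a radius $\lambda$, put

$$
\lambda(t)=\lambda-\frac{\ell t}{8T},\qquad W=\exp\Big(\lambda(t)|p|^s-2\chi\Gamma-\frac{t-T}T\Big),\qquad A=JW .\tag{2.3}
$$

The rate at which this norm weakens is measured by

$$
d=\delta+\mu,\qquad\delta(p)=\min\Big\{1,\frac{T+|p|}{T^2}\Big\}.
$$

### 2.4 Main estimates

The first estimate covers the initial amplification.

**Proposition 2.1** (Early times). *Under (1.7), the solution exists on $[0,T_0]$, and in the flat frame $\|(f,w)\|_{\lambda_3,16}\lesssim K\varepsilon$.*

The second is the main step. Its proof occupies §§4–6.

**Proposition 2.2** (One dyadic interval). *Let $T\ge T_0$ and $\lambda_1+\ell\le\lambda\le\lambda_0$. Suppose that*

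$$
\|\bar f(T)\|_\lambda+\|\bar a(T)\|_{\lambda,15}\le\epsilon\le\frac{c_*}{\beta K}.
$$

*Then the solution and its natural frame exist for $t\in[T,2T]$, and*

$$
\|\bar f(t)-e^{-(t-T)\mathsf D}\bar f(T)\|_{\lambda-\ell}+\|\bar a(t)-\bar a(T)\|_{\lambda-\ell,15}\le\epsilon T^{-1/4}.\tag{2.4}
$$

## 3 Continuation and early times

### 3.1 Proof of Lemma 2.1

Work in the flat frame. By (2.2), in every norm $\|\cdot\|_{\lambda,N}$,

$$
\|U\|_{\lambda,N}\lesssim\langle t\rangle\|(f,w)\|_{\lambda,N},\qquad\|\partial_z\varphi\|_{\lambda,N}\lesssim\|f\|_{\lambda,N}.\tag{3.1}
$$

Thus (2.1) is a transport system whose coefficients and sources have order zero. The energy method, based on (A.2) and (A.3) with $\lambda=0$, gives existence, uniqueness, continuous dependence and the continuation criterion.

For Gevrey regularity we argue as in [14], using the norms of index $s'$. Let $X=\|(f,w)\|_{\lambda,5}$. Since $e^x\le1+xe^x$,
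$$\|(f,w)\|_{\lambda,4}\le\|(f,w)\|_{H^4}+\lambda X.$$
On a compact time interval, and while $\lambda X\le1$, (A.2) and (A.3) give $X'\le CX$ provided $\dot\lambda=-C\lambda$. Here $C$ depends on the interval and on the Sobolev norms. If $\lambda(0)$ is small enough, the condition $\lambda X\le1$ persists. ∎

### 3.2 The symmetrizer

**Lemma 3.1.** *Let $0\le\vartheta(t,p)\le1$ for $t\le t_1$, and define the Hermitian matrix*

$$
H(t,p)=I+4\beta\int_t^{t_1}(\vartheta\gamma)(\tau,p)\,\mathsf U(\tau,t)^*\mathsf U(\tau,t)\,d\tau .
$$

*Then $I\le H\le K^2$ and $\partial_tH+H\mathsf M+\mathsf M^*H\le4\beta(1-\vartheta)\gamma$.*

*Proof.* By (2.2), $H\le1+4\pi\beta G^2\le K^2$. Since $\partial_t\mathsf U(\tau,t)=-\mathsf U(\tau,t)\mathsf M$,
$$\partial_tH+H\mathsf M+\mathsf M^*H=\mathsf M+\mathsf M^*-4\beta\vartheta\gamma.$$
Now use (1.4). ∎

### 3.3 Proof of Proposition 2.1

In the flat frame, $\partial_tf=\mathsf Mf-U\cdot\nabla f$. Take $\vartheta=1$ and $t_1=T_0$ in Lemma 3.1. Since $\gamma\le1/\rho$, (2.2) gives

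$$
0\le H-I\lesssim K^2T_0^2\langle p\rangle^{-1}.
$$

Let $\lambda$ decrease linearly from $\lambda_4$ to $\lambda_3$ on $[0,T_0]$, and put

$$
X=\|(H^{1/2}f,w)\|_{\lambda,16},\qquad Z=\||\nabla|^{s/2}H^{1/2}f\|_{\lambda,16}.
$$

The linear terms contribute nonpositively to the derivative of $X^2$. In the nonlinear term write $H=I+(H-I)$. The first part is estimated by (A.3) and (3.1). For the second, Cauchy–Schwarz, (A.2) and $s>1/2$ give

$$
\begin{aligned}
|\langle(H-I)(U\cdot\nabla f),f\rangle_{\lambda,16}|
&\lesssim KT_0\|U\cdot\nabla f\|_{\lambda,15+1/4}\|H^{1/2}f\|_{\lambda,16+1/4}\\
&\lesssim KT_0^2X(X^2+Z^2).
\end{aligned}
$$

Also $\|\partial_tw\|_{\lambda,16}\lesssim X^2$. Therefore

$$
\frac12\frac d{dt}X^2+\frac{\lambda_4-\lambda_3}{T_0}Z^2\lesssim KT_0^2X(X^2+Z^2).
$$

Initially $X\lesssim K\varepsilon$, and $K^2T_0^3\varepsilon\le16T_*^3c_0$ by (1.7). For small $c_0$, a continuity argument gives $X\le2X(0)$ on $[0,T_0]$. ∎

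### 3.4 Propositions 2.1 and 2.2 imply Theorem 1

Apply Lemma 2.3 at time $T_0$ in the flat frame. It yields

$$
\|\bar f(T_0)\|_{\lambda_2}+\|\bar a(T_0)\|_{\lambda_2,15}\le\epsilon_0:=CT_0^2K\varepsilon .
$$

By (1.7), $2\epsilon_0\le c_*/(\beta K)$. Let $T_j=2^jT_0$. For large $T_*$,

$$
\sum_j(\log T_j)^{-2}\le\lambda_2-\lambda_1,\qquad\prod_j(1+T_j^{-1/4})\le2 .
$$

Since $e^{-t\mathsf D}$ is a contraction, Proposition 2.2 applies successively at every $T_j$. The solution is therefore global, and

$$
\|\bar f(t)\|_{\lambda_1}+\|\bar a(t)\|_{\lambda_1,15}\le2\epsilon_0,\qquad t\ge T_0.
$$

The semigroup $e^{-t\mathsf D}$ fixes the first component. Summing (2.4) thus proves (iii).

Now apply Lemma 2.2, in the flat frame for $t\le T_0$ and in the natural frame for $t\ge T_0$. The coordinate changes have bounded Jacobians, so in $L^2\cap L^\infty$, and in the original variables,

$$
u^1_{\neq}=O(\epsilon_0\langle t\rangle^{-1}),\qquad
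\phi_{\neq},\ u^2,\ u_{\neq}\cdot\nabla n=O(\epsilon_0\langle t\rangle^{-2}),\qquad
\partial_tu^1_0=O(\epsilon_0\langle t\rangle^{-3}).
$$

Here we used that $u_{\neq}\cdot\nabla n$ equals $B\nabla^\perp\varphi\cdot\nabla f^2$ in any frame. Since $\partial_tn_0=-(u_{\neq}\cdot\nabla n)_0$, (ii) follows. Finally,

$$
\big(\partial_t+(y+u^1_0)\partial_x+\alpha\big)n_{\neq}=(\alpha-\kappa\partial_x)\phi_{\neq}-(u_{\neq}\cdot\nabla n)_{\neq}=O(\beta\epsilon_0\langle t\rangle^{-2}).
$$

Duhamel's formula bounds $n_{\neq}$ by $C\beta\epsilon_0(e^{-\alpha t/2}+\alpha^{-1}\langle t\rangle^{-2})$. As $\beta\epsilon_0\lesssim\beta^6G\varepsilon$, undoing the normalization gives (i). ∎

## 4 Multiplier and paraproduct tools

In this section $T\ge T_0$, $t\in[T,2T]$, and $\lambda$ is as in Proposition 2.2. On $\mathcal R(t)$ we have

$$
T/2\le|\xi|\le|p|\le3T|k|\le T^2,\qquad J\le T/10 .\tag{4.1}
$$

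**Lemma 4.1** (Rates). *For all frequencies $p,p'$ and all $l\neq0$,*

$$
J\delta\le d,\qquad\frac{|l|}{\rho(t,l,\xi)}\le10\,d(t,k,\xi),\tag{4.2}
$$

$$
\delta(p)\lesssim\langle r\rangle\delta(p'),\qquad d(p)\lesssim\langle r\rangle d(p').\tag{4.3}
$$

*For $k\ne0$,*

$$
\gamma\lesssim d,\qquad T\gamma\lesssim Jd,\qquad|p|\rho^{-2}\lesssim J^2\delta.\tag{4.4}
$$

*Finally,*

$$
J(p)\lesssim\langle r\rangle J(p')\ \text{ if }k=k',\qquad
J(p)J(p')\delta(p')\lesssim\langle r\rangle^3d(p')\ \text{ if }k\ne k'.\tag{4.5}
$$

*Proof.* On $\mathcal R$, (4.1) gives $\delta\le4|k|/T$, so $J\delta\le|k|/\rho=\mu$. This proves the first part of (4.2). The second is clear if $(l,\xi)\in\mathcal R$. Otherwise $|l|t\le|\xi|+\rho$ and $\rho>T/10$ give
$$|l|/\rho\le\min\{1,\ 10|\xi|T^{-2}+T^{-1}\}\le10\delta.$$

The function $T\delta$ is at least $1$ and is $1$-Lipschitz. The same is true of $\rho$ as a function of $\xi$. This gives the first parts of (4.3) and (4.5). It also shows that if $\mu(t,\xi)=|l|/\rho(t,l,\xi)$, then
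$$\mu(t,\xi)\lesssim\langle r\rangle|l|/\rho(t,l,\xi')\lesssim\langle r\rangle d(p'),$$
which completes (4.3).

The first two bounds in (4.4) follow from (4.2), $\rho\ge1$ and $T/\rho\le10J$. The third holds on $\mathcal R$ because $\delta\ge|p|/T^2$ there. Off $\mathcal R$ it follows from $\rho\ge T/10$ and $\rho\ge|p|/(4T)$.

If $k\neq k'$ and both frequencies are resonant, then $|r|\ge T/2\ge J$. So whenever $k\ne k'$ we have $J(p)J(p')\le\langle r\rangle(J(p)+J(p'))$. Now (4.2) and (4.3) give the second part of (4.5). ∎

**Lemma 4.2** (Weights). *For large $T_*$,*

$$
W(p)\lesssim\langle r\rangle^8e^{\lambda|r|^s}W(p'),\tag{4.6}
$$

$$
W(p)\lesssim\langle r\rangle^8e^{s\lambda|r|^s}W(p')\quad\text{if }|r|\le|p'|,\tag{4.7}
$$

$$
A\ge W\gtrsim\langle p\rangle^{-8}e^{(\lambda-3\ell/8)|p|^s},\tag{4.8}
$$

$$
-\partial_t\log A\ge d+\frac\ell{16T}|p|^s .\tag{4.9}
$$

*Proof.* Let $g(\zeta)=\langle\zeta\rangle^{-1}\mathbf 1_{|\zeta|\le T/10}$. Substituting $\zeta=\xi-l\tau$ in each term of $\Gamma$ gives

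$$
|\partial_\xi\Gamma|\le\sum_lg(\xi-lt)+\sum_lg(\xi-lT).
$$

An interval of length $h\le T/2$ meets the support of at most one term of each sum. The integral of each sum over it is therefore at most $2\log(1+h)$. Over a longer interval it is $O(hT^{-1}\log T)$. Using also $0\le\Gamma\le T$ and $|\nabla\chi|\le T^{-2}$, we find

$$
\begin{aligned}
|(\chi\Gamma)(p)-(\chi\Gamma)(p')|&\le4\log(1+|r|)+C\min\{|r|T^{-1}\log T,\ T\}\\
&\le4\log(1+|r|)+\tfrac{\ell}{32}|r|^s .
\end{aligned}
$$

The last step holds because the minimum is at most $T^{1-2s}(\log T)^s|r|^s$ and $s>1/2$. Since $\lambda-\ell/4\le\lambda(t)\le\lambda-\ell/8$, (A.1) now gives (4.6) and (4.7). Taking $p'=0$, where $\Gamma=0$, gives (4.8).

For $|p|\le T^2$ we have $\chi=1$, $|\partial_t\log J|\le\mu$ and $\delta\le T^{-1}+T^{-2s}|p|^s$. For $|p|>T^2$ we have $J=1$ and $d\le2\le2T^{-2s}|p|^s$. Since $2T^{-2s}\le\ell/(16T)$, (4.9) follows in both cases. ∎

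By these lemmas, the weights $d^{\pm1/2}A$ and $d^{1/2}(J\delta)^{-1}W$ are admissible in the sense of Appendix B.

We split products as $gh=g_{Lo}h_{Hi}+g_{Hi}h_{Lo}$, according to which factor has the larger frequency. The frequency of the $Hi$ factor is always called $p'$. Suppose that, for a fixed $N$, we have $M_1(p)\lesssim\langle r\rangle^NM_2(p')$ for the interactions under consideration. Then (4.7), Young's inequality and $\lambda'>s\lambda_0$ give

$$
\|M_1W(g_{Lo}h_{Hi})\|\lesssim\|g\|_{\lambda'}\|M_2Wh\| .\tag{4.10}
$$

The same bound holds if a derivative falls on $g$.

## 5 High norm estimate

We begin the proof of Proposition 2.2. Work in the fixed frame $a=\bar a(T)$, so that $w(T)=0$ and $f(T)=\bar f(T)$. Let $[T,T']\subset[T,2T]$ be an interval on which the *bootstrap hypothesis*

$$
\|f(t)\|_{\lambda_1}\le2\epsilon\tag{5.1}
$$

holds. By Lemma 2.2, after integrating $\partial_tw$,

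$$
\|\nabla\varphi\|_{\lambda'}+\|U\|_{\lambda'}\lesssim\epsilon T^{-2}.\tag{5.2}
$$

Take $\vartheta=\mathbf 1_{\mathcal R}$ and $t_1=2T$ in Lemma 3.1. By (4.1), $H=I$ and $J=1$ unless $T/2\le|p|\le T^2$. Define

$$
\begin{gathered}
\mathcal E=\|H^{1/2}Af\|^2+T^2\|Aw\|^2,\qquad Z=\||\nabla|^{s/2}Af\|,\\
\mathcal D^2=\|d^{1/2}H^{1/2}Af\|^2+T^2\|d^{1/2}Aw\|^2.
\end{gathered}
$$

Since $\log K\lesssim\beta\le T^{1/2}$, we have $KT\le e^{\ell(T/2)^s/8}$. Hence $\mathcal E(T)\le\epsilon^2$.

Write the equation as $\partial_tf=\mathsf Mf+\mathsf L(\varphi-\Delta_L^{-1}\omega_{\neq})-U\cdot\nabla f$. By Lemma 3.1 and (4.9),

$$
\begin{aligned}
\frac12\mathcal E'+\mathcal D^2+\frac\ell{16T}Z^2\le{}&2\beta\|\mathbf 1_{\mathcal R^c}\gamma^{1/2}Af\|^2
+|\langle HA\mathsf L(\varphi-\Delta_L^{-1}\omega_{\neq}),Af\rangle|\\
&+|\langle HA(U\cdot\nabla f),Af\rangle|+T^2|\langle A\partial_tw,Aw\rangle| .
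\end{aligned}\tag{5.3}
$$

We shall repeatedly use

$$
|\langle HAg,Af\rangle|\le K\|d^{-1/2}Ag\|\,\mathcal D .\tag{5.4}
$$

Lemma B.1, (4.4) and $\delta^{-1}\le T$ give

$$
\|d^{1/2}A\Delta_L\varphi\|+\|d^{1/2}(J\delta)^{-1}WU\|+\|d^{-1/2}AU^2\|\lesssim\mathcal D,\tag{5.5}
$$

where $U^2=B\partial_z\varphi$ is the second component of $U$.

### 5.1 Linear terms

Off $\mathcal R$ we have $\gamma\lesssim\min\{|k|T^{-2},T^{-1}\}\le T^{-1-s}|p|^s$. The first term on the right of (5.3) is therefore at most $CT^{-1/2-s}Z^2$.

For the second term, (4.4) and Lemma B.1 give

$$
\|d^{-1/2}A\mathsf L(\varphi-\Delta_L^{-1}\omega_{\neq})\|\lesssim\beta\|d^{1/2}A(\Delta_L\varphi-\omega_{\neq})\|\lesssim\beta\epsilon\mathcal D .
$$

By (5.4), it contributes at most $C\beta K\epsilon\mathcal D^2$.

### 5.2 Reaction

This is the part $U_{Hi}\cdot\nabla f_{Lo}$. If the low-frequency factor is $f_{\neq}$, then $k\ne k'$, and (4.3) and (4.5) give

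$$
(d^{-1/2}J)(p)\lesssim\langle r\rangle^4\big(d^{1/2}(J\delta)^{-1}\big)(p').
$$

If it is $f_0$, then $k=k'$ and only $U^2$ appears. In that case $(d^{-1/2}J)(p)\lesssim\langle r\rangle^2(d^{-1/2}J)(p')$. In both cases (4.10), (5.1) and (5.5) yield

$$
\|d^{-1/2}A(U_{Hi}\cdot\nabla f_{Lo})\|\lesssim\epsilon\mathcal D .
$$

So the reaction contributes at most $CK\epsilon\mathcal D^2$.

### 5.3 Transport

This is the part $U_{Lo}\cdot\nabla f_{Hi}$. Consider first the interactions with $\min\{|p|,|p'|\}<2T^2$. For these, $T^{-2}|p'|\lesssim\langle r\rangle\delta(p)$. By (4.2) and (4.3),

$$
(d^{-1/2}J)(p)\,T^{-2}|p'|\lesssim\langle r\rangle^2d^{1/2}(p').
$$

By (4.10), (5.2) and (5.4), they contribute at most $CK\epsilon\mathcal D^2$.

For the remaining interactions $|p|,|p'|\ge2T^2$. There $H=I$ and $A=e^{\lambda(t)|p|^s-(t-T)/T}$. Put $g=\mathbf 1_{|p|\ge2T^2}Af$. Up to a constant, the term is

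$$
\iint_{|r|\le|p'|}\frac{A(p)}{A(p')}\,\big(ip'\cdot\hat U(r)\big)\,\hat g(p')\cdot\overline{\hat g(p)}\,dp'\,dp .
$$

We compare it with $\langle U\cdot\nabla g,g\rangle=-\frac12\int(\nabla\cdot U)|g|^2$, which is $O(\epsilon T^{-2}\|g\|^2)$. For $|r|\le|p'|$, (A.1) gives

$$
|p'|\,\Big|\frac{A(p)}{A(p')}-1\Big|\lesssim\langle r\rangle^2e^{s\lambda|r|^s}|p|^{s/2}|p'|^{s/2}.
$$

In the part of $\langle U\cdot\nabla g,g\rangle$ where $|r|>|p'|$, we bound $|p'|$ by $|r|$. By (5.2) and Young's inequality, these interactions contribute at most $C\epsilon T^{-2}Z^2$.

### 5.4 Forcing of the zonal flow

We use $\partial_tw=(\omega\partial_z\varphi)_0$ and the fact that $A=W$ for $k=0$. By (4.10), (5.1) and (5.2),

$$
T\|d^{-1/2}A\partial_tw\|\lesssim\epsilon T^{-1}\|d^{-1/2}W\omega\|+\epsilon\|d^{-1/2}WT\gamma\Delta_L\varphi\|\lesssim\epsilon\mathcal D .
$$

The last step uses $d\ge1/T$, (4.4) and (5.5). This term contributes at most $C\epsilon\mathcal D^2$.

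### 5.5 Improvement of the bootstrap hypothesis

Altogether the right side of (5.3) is at most

$$
C\beta K\epsilon\,\mathcal D^2+CT^{-1/2-s}Z^2 .
$$

For small $c_*$ and large $T_*$ it is absorbed on the left. Thus $\mathcal E\le\epsilon^2$, and (4.8) gives $\|f\|_{\lambda-\ell/2}\lesssim\ell^{-C}\epsilon$. Lemma 2.2 with $\eta=\ell/4$ then shows that

$$
\|(f,\ a,\ T^2w,\ T^2U,\ T^2\nabla\varphi)\|_{\lambda-3\ell/4,16}\lesssim\ell^{-C}\epsilon .\tag{5.6}
$$

Insert this into Duhamel's formula for $\partial_t+\mathsf D$ in (2.1). Since $\beta\le T^{1/2}$,

$$
\|f(t)-e^{-(t-T)\mathsf D}f(T)\|_{\lambda-3\ell/4}\le C\ell^{-C}\beta T^{-1}\epsilon\le\tfrac12T^{-1/4}\epsilon .\tag{5.7}
$$

This improves (5.1). By continuity and Lemma 2.1, the solution exists on $[T,2T]$ and satisfies (5.6) and (5.7) there.

## 6 Coordinate system control

*Proof of Lemma 2.3.* Fix $t$. For $\tau\in[0,1]$ consider the coordinates

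$$
v_\tau=v+\tau w(t,v),\qquad z_\tau=x-tv_\tau .
$$

They are well defined because $\partial_vw$ is small, and $v_1=y+u^1_0$ is the natural coordinate. Let $w_\tau,f_\tau,a_\tau$ denote the functions $w(t)$, $f(t)$ and $y-v_\tau$, expressed in these coordinates. The chain rule gives

$$
(\partial_\tau+V\cdot\nabla)(w_\tau,f_\tau,a_\tau)=(0,0,-w_\tau),\qquad V=w_\tau\,(-t,1).
$$

Let $Y(\tau)=\|(t^2w_\tau,f_\tau,a_\tau)\|_{\lambda-\tau t^{-1/2},16}$. While $Y\le2X$, the same norm of $V$ is $O(X/t)=O(t^{-7/8})$. In (A.3), the term containing $|\nabla|^{s/2}$ is then absorbed by the decrease of the radius. Hence $Y'\lesssim t^{-7/8}Y$, and $Y\le2X$ on all of $[0,1]$.

The equation and (A.2) now give $\|\partial_\tau(f_\tau,a_\tau)\|_{\lambda-t^{-1/2},15}\lesssim Xt^{-7/8}$. Integrating in $\tau$ proves the lemma. ∎

*End of the proof of Proposition 2.2.* By (5.6), Lemma 2.3 applies at each $t\in[T,2T]$, with radius $\lambda-3\ell/4$ and $X=C\ell^{-C}\epsilon$. For large $T_*$, the radius lost is at most $\ell/4$, and the total change in $f$ and $a$ is at most $\frac12T^{-1/4}\epsilon$. Together with (5.7), this gives (2.4). ∎

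The proof of Theorem 1 is complete.

## 7 Above the threshold: proof of Theorem 2

We return to the original units and variables. Constants may now depend on $\alpha,\kappa,b,\lambda_0,s$, but not on $S$.

### 7.1 The growing wave packet

Choose $k_0\ge1$, $\zeta_1<\zeta_2$ and $\theta>0$ such that

$$
b':=\frac1{k_0}\int_{\zeta_1}^{\zeta_2}\Lambda(k_0,\zeta)\,d\zeta>b,\qquad
\Lambda(k_0,\cdot)\ge\Lambda_1>\frac{\Lambda_*}2\ \text{ on }[\zeta_1-\theta,\zeta_2+\theta].
$$

Let $e_+(\xi)$ be a continuous unit eigenvector of $\mathsf M(k_0,\xi)$ for $\sigma_+$. Define a real datum by

$$
\hat f_{in}(k_0,\xi)=e^{-(b+b')/(2S)}\,\mathbf 1_{[\zeta_2,\zeta_2+\theta]}(\xi)\,e_+(\xi),
$$

the conjugate mode, and zero otherwise. For small $S$ it has the required size.

Let $f_L$ be the linear solution, $h(t)=\|f_L(t)\|$, and $t_1=(\zeta_2-\zeta_1+\theta)/(Sk_0)$. During $[0,t_1]$, each frequency $\xi-Sk_0t$ of the packet stays in $[\zeta_1-\theta,\zeta_2+\theta]$ and crosses $[\zeta_1,\zeta_2]$. By Proposition 1.1,

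$$
h(\tau)\lesssim e^{-\Lambda_1(t-\tau)}h(t)\quad(0\le\tau\le t\le t_1),\qquad h(t_1)\gtrsim e^{(b'-b)/(2S)} .\tag{7.1}
$$

The eigenvector satisfies $e^1_++e^2_+\ne0$, since otherwise the first row of $\mathsf M$ would give $\sigma_+e^1_+=0$. By compactness and Proposition 1.1, $\|u^2_L(t)\|\gtrsim h(t)$ on $[0,t_1]$.

### 7.2 The nonlinear correction

Let $Y=\|f\|_{H^5}+\|u^1_0\|$, so that $\|u\|_{H^6}\lesssim Y$. The map $f\mapsto\mathsf L\phi_{\neq}$ gains one derivative, and $\mathsf D\ge0$. Hence (A.3) with $\lambda=0$ and (1.6) give

$$
Y'\le C(S+Y)Y+C\|f\|_{H^4}\le\tfrac12\Lambda_1Y+C\|f\| .
$$

The last step uses interpolation, and holds while $S$ and $Y$ are below a fixed constant $c$.

Fix a small $h_*>0$ and let $t_*$ be the first time at which $h=h_*$. By (7.1), $0<t_*<t_1$ for small $S$. Consider times $t\le t_*$ up to which

$$
Y\le c,\qquad\|f-f_L\|\le h.\tag{7.2}
$$

Since $Y(0)\lesssim h(0)$, Gronwall's inequality and (7.1) give $Y\le C_2h$. By (1.5), the linear flow has $L^2$ operator norm $O(e^{\Lambda_*t})$. Duhamel's formula and $2\Lambda_1>\Lambda_*$ therefore give

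$$
\|(f-f_L)(t)\|\lesssim\int_0^te^{\Lambda_*(t-\tau)}Y(\tau)^2d\tau\lesssim h(t)^2 .
$$

For small $h_*$ these bounds improve (7.2), so the solution exists and satisfies them up to $t_*$. At that time

$$
\|u^2(t_*)\|\ge c'h_*-Ch_*^2\ge\tfrac12c'h_*=:c_1 .\qquad∎
$$

## Appendix A. Gevrey inequalities

For $0<s<1$ and $r=p-p'$,

$$
\begin{gathered}
|p|^s\le|p'|^s+|r|^s,\qquad|p'|\,\big||p|^s-|p'|^s\big|\le|r|\,|p'|^s,\\
|p|^s\le|p'|^s+s|r|^s\quad\text{if }|r|\le|p'|.
\end{gathered}\tag{A.1}
$$

The second inequality is $|x^s-1|\le|x-1|$ for $x\ge0$. The third is $(1+x)^s\le1+sx\le1+sx^s$ for $0\le x\le1$.

We also use $\langle p\rangle^Ne^{-\eta|p|^s}\lesssim\eta^{-N/s}$ for $0<\eta\le\lambda_0$, which trades radius for derivatives. For $N\ge4$, (A.1) and Young's inequality give

$$
\|gh\|_{\lambda,N}\lesssim\|g\|_{\lambda,4}\|h\|_{\lambda,N}+\|g\|_{\lambda,N}\|h\|_{\lambda,4}.\tag{A.2}
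$$

**Lemma A.1** (cf. [14]). *For $N\ge5$, $0\le\lambda\le\lambda_0$, and real $V$ and $g$,*

$$
\begin{aligned}
|\langle V\cdot\nabla g,g\rangle_{\lambda,N}|\lesssim{}&\|V\|_{\lambda,4}\big(\|g\|_{\lambda,N}^2+\lambda\||\nabla|^{s/2}g\|_{\lambda,N}^2\big)\\
&+\|V\|_{\lambda,N}\|g\|_{\lambda,4}\|g\|_{\lambda,N}.
\end{aligned}\tag{A.3}
$$

*Proof.* Let $M=\langle p\rangle^Ne^{\lambda|p|^s}$. Subtract $\langle V\cdot\nabla Mg,Mg\rangle$, which is bounded by $\|\nabla V\|_\infty\|Mg\|^2$. The remaining kernel is bounded by $|\hat V(r)|\,|p'|\,|M(p)-M(p')|$. For $|r|\le|p'|/2$, the mean value theorem gives

$$
|p'|\,|M(p)-M(p')|\lesssim|r|e^{\lambda|r|^s}M(p')\big(1+\lambda|p|^{s/2}|p'|^{s/2}\big).
$$

For $|r|>|p'|/2$ we have $M(p)+M(p')\lesssim M(r)e^{\lambda|p'|^s}$. Young's inequality concludes the proof. ∎

## Appendix B. Elliptic estimates

A weight $M$ is *admissible* at radius $\lambda$ if

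$$
M(k,\xi)\lesssim\langle\xi-\xi'\rangle^{12}e^{\lambda|\xi-\xi'|^s}M(k,\xi').
$$

**Lemma B.1.** *Let $M$ be admissible and $\|a\|_{\lambda,15}\le\epsilon\le c_*$. Then*

$$
\|M(Bg)\|\lesssim\|Mg\|,\qquad\|M(\Delta_L\varphi-\omega_{\neq})\|\lesssim\epsilon\|M\omega_{\neq}\| .
$$

*Proof.* For functions of $v$, let $[g]=\int\langle\xi\rangle^{12}e^{\lambda|\xi|^s}|\hat g|\,d\xi$. Up to a constant this is an algebra norm, and it controls the norm of multiplication by $g$ on the space weighted by $M$. Since $[a']+[a'']\lesssim\epsilon$, a geometric series gives
$$[B-1]+[B^2-1]+[BB']\lesssim\epsilon.$$
This proves the first claim. The elliptic equation in (2.1) reads

$$
\big(I+(B^2-1)\partial_L^2\Delta_L^{-1}+BB'\partial_L\Delta_L^{-1}\big)\Delta_L\varphi=\omega_{\neq}.
$$

For $k\ne0$ both Fourier multipliers here are bounded by $1$. The operator is therefore $I+O(\epsilon)$, both on $L^2$ and on the weighted space. A Neumann series proves the second claim. ∎

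*Proof of Lemma 2.2.* Lemma B.1 with $M=e^{\lambda|p|^s}$ gives $\|\Delta_L\varphi\|_\lambda\lesssim X$. Since $B-1=-Ba'$, it also gives $\|B-1\|_\lambda\lesssim1$. By (2.2), the symbols of $\Delta_L^{-1}$ and $\partial_L\Delta_L^{-1}$ are $O(\langle p\rangle^2\langle t\rangle^{-2})$ and $O(\langle p\rangle\langle t\rangle^{-1})$ respectively. Trading radius for derivatives and using (A.2) gives the first three bounds. The last follows from the second formula for $\partial_tw$ in (2.1). ∎
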